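\documentclass[a4paper,12pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\def\Z{{\mathbb Z}}
\def\DD{{\mathcal D}}\def\GG{{\mathcal G}}\def\HH{{\mathcal H}}
\def\MM{{\mathcal M}}\def\PP{{\mathcal P}}\def\RR{{\mathcal R}}
\def\Sym{{\rm Sym}}

\begin{document}

\title{\bf On singular Artin groups and virtual braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the conjugacy problem for two classical extensions of the braid groups. First, we show that every singular Artin group of spherical type, and in particular the singular braid group, is a Garside group. Next, we show that the singular Artin groups of type FC are Helly groups. They are therefore biautomatic, have finite classifying spaces, and have solvable conjugacy problem. This settles a problem raised by Godelle and Paris in 2003. Finally, we prove that the virtual braid group $VB_n$ is a retract of a Helly group. It follows that $VB_n$ has solvable conjugacy problem and satisfies a quadratic isoperimetric inequality.
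\end{abstract}

\section{Introduction}

Fix a finite set $S$ and a Coxeter matrix $(m_{st})$ over $S$, with Coxeter graph $\Gamma$ and Coxeter group $W$. For $s\neq t$ with $m_{st}<\infty$, let $\Delta_{st}$ be the alternating word $\sigma_s\sigma_t\sigma_s\cdots$ of length $m_{st}$. The {\it Artin group} $A$ of $\Gamma$ has generators $\sigma_s$, $s\in S$, and relations $\Delta_{st}=\Delta_{ts}$. For $X\subset S$, the subgroup $A_X$ generated by the $\sigma_s$, $s\in X$, is the Artin group of the full subgraph $\Gamma_X$, and $A_X\cap A_Y=A_{X\cap Y}$ (see \cite{Lek}). The graph $\Gamma$ is of {\it spherical type} if $W$ is finite. It is of {\it type FC} if $\Gamma_X$ is of spherical type whenever $m_{st}<\infty$ for all $s,t\in X$.

A {\it Garside structure} on a group $G$ consists of a submonoid $M$ and an element $\Delta\in M$ with the following properties.

\smallskip
$\bullet$ The relation $g\le h\Leftrightarrow g^{-1}h\in M$ is a lattice order on $G$, and its intervals are finite.

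\smallskip
$\bullet$ The left and right divisors of $\Delta$ in $M$ form the same set $\PP$, and $\PP$ generates $M$.

\smallskip\noindent
The elements of $\PP$ are called {\it simple}. In such a {\it Garside group}, $\Delta$ normalizes $M$, there is no torsion, and the generators $\PP$ with the relations $p\cdot q=pq$ (for $p,q,pq\in\PP$) form a presentation (see \cite{DDGKM}). A {\it Helly graph} is a connected graph in which every family of pairwise intersecting balls has a common vertex. A {\it Helly group} is a group that acts properly and cocompactly on a locally finite Helly graph.

Garside \cite{Gar} solved the conjugacy problem for braids. Brieskorn and Saito \cite{BrSa} and Deligne \cite{Del} extended his method to the spherical type, and Dehornoy and Paris \cite{DePa} isolated the notion of a Garside group. A second Garside structure on the spherical type Artin groups, the dual one, is due to Birman, Ko and Lee \cite{BKL} for braids, and to Bessis \cite{Bes} and Brady and Watt \cite{BrWa} in general. Huang and Osajda \cite{HuOs} proved that Garside groups and Artin groups of type FC are Helly groups. Helly groups are biautomatic \cite{CCGHO}, so their conjugacy problem is solvable.

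The {\it singular Artin group} $\tilde A$ of $\Gamma$ is obtained from $A$ by adding generators $\tau_s$, $s\in S$, and the relations
$$
\begin{array}{cl}
\sigma_s\tau_s=\tau_s\sigma_s &\text{for } s\in S,\\
\Delta_{st}\tau_s\Delta_{st}^{-1}=\tau_s &\text{if } m_{st} \text{ is even},\\
\Delta_{st}\tau_s\Delta_{st}^{-1}=\tau_t &\text{if } s\ne t \text{ and } m_{st} \text{ is odd},\\
\tau_s\tau_t=\tau_t\tau_s &\text{if } m_{st}=2.
\end{array}
$$
If the $\tau_s$ are not inverted, the same presentation defines the {\it singular Artin monoid} $SA$, which embeds in $\tilde A$ (see \cite{GoPa1}). In type $A_{n-1}$ one obtains the singular braid monoid of Baez \cite{Bae} and Birman \cite{Bir}, and the singular braid group of Fenn, Keyman and Rourke \cite{FKR}. Conjugacy in the monoid was treated by Vershinin \cite{Ver} for braids and by Corran \cite{Cor} for the spherical type. Orevkov \cite{Ore} solved the word problem in the singular braid group. Godelle and Paris ended their paper \cite{GoPa1} with the conjugacy problem in $\tilde A$, which was open even for braids. As far as we know, it has remained so.

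The {\it virtual braid group} $VB_n$ was introduced by Kauffman \cite{Kau}. Its word problem was solved in \cite{GoPa2} and \cite{BCP}. Actions of $VB_n$ and of its generalizations on nonpositively curved complexes have been studied recently in \cite{GaPa} and \cite{GaMa}, but these actions have infinite stabilizers. We know of no earlier solution to the conjugacy problem in $VB_n$.

The aim of this paper is to solve both conjugacy problems.

After a short Section 2 on normal forms, we prove in Section 3 that $\tilde A$ is a Garside group if $\Gamma$ is of spherical type. The positive monoid generated by the $\sigma_s$ and the $\tau_s$ is of no use here, because $\tau_s$ and $\tau_t$ have no common multiple in it when $m_{st}\ge3$. Instead, we split each atom $r$ of the dual monoid into two commuting halves, $\tau_r$ and $\tau_r^{-1}r$, and we keep the same Garside element. The idea of factoring the generators of a dual monoid was used, for a different purpose, by McCammond and Sulway \cite{McSu}.

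In Section 4 we show that certain iterated amalgams of Garside groups are Helly groups. The strategy is that of Huang and Osajda, with an argument that applies to arbitrary Garside structures. In Section 5 we deduce that the singular Artin groups of type FC are Helly groups, and we solve the conjugacy problem in $\tilde A$ and in $SA$ for this type.

In Section 6 we construct a Helly group that retracts onto $VB_n$. It is obtained by enlarging each parabolic subgroup of affine type by an infinite cyclic group, a device suggested by the work of Haettel and Huang \cite{HaHu}. Section 7 lists some cases that our methods do not reach.

\section{Normal forms}

In this section we set up the normal form in $\tilde A$ that will be used in Section 3. We assume that $\Gamma$ is of type FC.

Let $\Upsilon$ be the set of conjugates in $A$ of the $\sigma_s$. Let $\Omega$ be the graph with vertex set $\Upsilon$ in which two distinct vertices are joined when they commute. Let $\GG(\Omega)$ be the group with generators $\tau_u$, $u\in\Upsilon$, and relations $\tau_u\tau_v=\tau_v\tau_u$ for the edges $\{u,v\}$ of $\Omega$. Let $\MM(\Omega)$ be the monoid with the same presentation.

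\begin{prop}[Godelle--Paris {\cite[Propositions 2.1 and 3.1]{GoPa1}}]\label{semi}
We have $SA=\MM(\Omega)\rtimes A$ and $\tilde A=\GG(\Omega)\rtimes A$, where $\tau_{\sigma_s}=\tau_s$ and $\alpha\tau_u\alpha^{-1}=\tau_{\alpha u\alpha^{-1}}$ for $\alpha\in A$. \qed
\end{prop}

If $g=\omega\alpha$ with $\omega\in\GG(\Omega)$ and $\alpha\in A$, we call $\omega$ the {\it singular part} of $g$. For $u\in\Upsilon$, put
$$
a_u=\tau_u\,,\qquad b_u=\tau_u^{-1}u\,.
$$
These two elements are the {\it halves} of $u$. If $y$ is one of them, then $y^*$ denotes the other, and $\bar y=u$ is the {\it label} of $y$. Thus $yy^*=y^*y=\bar y$. Halves with commuting labels commute, and $\alpha y\alpha^{-1}$ is a half with label $\alpha\bar y\alpha^{-1}$ for all $\alpha\in A$. There are two retractions $\theta_a,\theta_b:\tilde A\to A$, given by
$$
\theta_a(a_u)=\theta_b(b_u)=u\,,\qquad \theta_a(b_u)=\theta_b(a_u)=1\,.
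$$

Let $x=y_1\cdots y_l$ be a word in halves. We write $\bar x=\bar y_1\cdots\bar y_l\in A$. A {\it swap} exchanges two adjacent letters of $x$ whose labels are distinct and commute. We say that $x$ is {\it reduced} if no sequence of swaps produces two adjacent letters $yy^*$. We say that a half $y$ is {\it initial} in $x$ if some sequence of swaps brings it to the front.

\begin{lemma}\label{nf}
(1) A word in $l$ halves is reduced if and only if its singular part has length $l$ in $\GG(\Omega)$.

(2) If $x,x'$ are reduced and $x\alpha=x'\alpha'$ with $\alpha,\alpha'\in A$, then $x$ and $x'$ differ by swaps, and $\alpha=\alpha'$.

(3) If $x$ is reduced and $yx$ is not, then $y^*$ is initial in $x$.
\end{lemma}

\begin{proof}
Let $x=y_1\cdots y_l$ and $g_i=\theta_b(y_1\cdots y_i)$. The singular part of $x$ is represented by the word $\tau_{u_1}^{\varepsilon_1}\cdots\tau_{u_l}^{\varepsilon_l}$, where
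$$
u_i=g_{i-1}\bar y_ig_{i-1}^{-1}=g_i\bar y_ig_i^{-1}\,,
$$
and $\varepsilon_i$ is $1$ for a half $a_u$ and $-1$ for a half $b_u$. This word determines $x$, letter by letter from the left. Conjugation by $g_i$ sends $(\bar y_i,\bar y_{i+1})$ to $(u_i,u_{i+1})$. Hence swaps correspond to exchanges of adjacent commuting generators of $\GG(\Omega)$, and subwords $yy^*$ correspond to pairs of adjacent mutually inverse letters. The three assertions now follow from the usual normal form theorem for graph groups \cite{Gre}.
\end{proof}

\section{Garside structure}

Throughout this section $\Gamma$ is of spherical type and $S$ is totally ordered. Let $\delta$ be the product of the $\sigma_s$ in increasing order. We first collect the facts that we need on the dual monoid.

\begin{prop}[Bessis \cite{Bes}, Brady--Watt \cite{BrWa}]\label{dual}
There is a finite set $\RR\subset\Upsilon$, containing the $\sigma_s$, which generates a monoid $B$ such that $(B,\delta)$ is a Garside structure on $A$. Call the elements of $\RR$ {\rm atoms}, and let $\DD$ be the set of simple elements.

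\smallskip
(1) If a product of atoms $r_1\cdots r_l$ is simple, then the $r_i$ are distinct, the product equals $r_1\vee\dots\vee r_l$, and every subword, consecutive or not, is simple.

\smallskip
(2) Every simple element has the same left and right divisors.

\smallskip
(3) Every atom occurs in a factorization of $\delta$ into atoms. Any two such factorizations are connected by moves $rr'\leftrightarrow r'(r'^{-1}rr')$ on adjacent atoms.

\smallskip
(4) Let $X\subset S$, and let $\RR_X$, $\DD_X$ be the corresponding sets for $A_X$ with the induced order on $X$. Then $\RR_X=\RR\cap A_X$ and $\DD_X=\DD\cap A_X$. If a product of atoms lies in $A_X$, then so does each of its factors. \qed
\end{prop}

Part (4) says that $A_X$ is a standard parabolic subgroup of $(B,\delta)$ in the sense of \cite{God}. It can be read off from \cite{Bes} as follows. The atoms correspond bijectively to the reflections of $W$, and those of $\RR_X$ to the reflections of $W_X$. The monoid $B$ is presented by the relations in (3), which preserve the span of the roots of the letters. So every factorization of an element of $B_X$ uses only $\RR_X$. If $g\in B\cap A_X$, then $\delta_X^kg\in B_X$ for large $k$, so $g\in B_X$. The statement on $\DD_X$ then follows from (1).

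We will often use two consequences of (1) and (2). Let $r,r'\in\RR$ and $w\in\DD$.
\begin{equation}\label{conj}
rw\in\DD\ \Rightarrow\ w^{-1}rw\in\RR\,,\qquad wr\in\DD\ \Rightarrow\ wrw^{-1}\in\RR\,.
\end{equation}
\begin{equation}\label{comm}
\text{For } r\neq r':\quad rr'=r'r\ \Leftrightarrow\ rr'\in\DD \text{ and } r'r\in\DD\,.
\end{equation}
In (\ref{comm}), each side implies that $rr'=r\vee r'=r'r$.

Let $\HH=\{a_r,b_r\,;\ r\in\RR\}$, and let $M$ be the submonoid of $\tilde A$ generated by $\HH$. Let $\PP$ be the set of products $xw$, where $x$ is a word in $\HH$, $w\in\DD$, and $\bar xw\in\DD$. In such a product the labels of $x$ are distinct, so $x$ is reduced.

\begin{thm}\label{garside}
The pair $(M,\delta)$ is a Garside structure on $\tilde A$, and $\PP$ is its set of simple elements.
\end{thm}

For instance, the singular braid group on three strings has a Garside structure with $1+6+15+6+1=29$ simple elements. The rest of this section proves Theorem \ref{garside}, by means of the following criterion.

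\begin{prop}[{\cite[Theorem 0.5.2]{Bes}}, see also \cite{DDGKM}]\label{crit}
Let $M$ be the submonoid of a group generated by a finite set $\HH$, and suppose that some homomorphism to $\Z$ sends all of $\HH$ to $1$. Let $\Delta\in M$ have the same set $\PP$ of left and right divisors, and suppose that $\PP$ is a lattice for left divisibility. Then the group
$$
\hat G=\langle\,\PP\ |\ p\cdot q=pq \text{ for } p,q,pq\in\PP\,\rangle
$$
has a Garside structure with Garside element $\Delta$ and set of simple elements $\PP$. \qed
\end{prop}

The homomorphism $\deg:\tilde A\to\Z$ defined by $\sigma_s\mapsto2$ and $\tau_s\mapsto1$ sends $\HH$ to $1$. Write $g\le h$ if $g^{-1}h\in M$. Since $B\subset M$ and $\theta_b(M)=B$, this order extends the dual order on $A$. Call $p\in M$ a {\it factor} of $\delta$ if $\delta=mpm'$ for some $m,m'\in M$. As $\delta$ normalizes $\RR$, it normalizes $M$. So the left divisors, the right divisors and the factors of $\delta$ in $M$ coincide.

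\begin{lemma}\label{factor}
Every factor $p$ of $\delta$ can be written as $p=xw$, where $x$ is a reduced word in $\HH$ and $w\in B$. Moreover, if $y\in\HH$ and $y\le p$, then either $y$ is initial in $x$ or $\bar y\le w$.
\end{lemma}

\begin{proof}
We use induction on $\deg p$, the case $p=1$ being trivial. Let $y\in\HH$ with $y\le p$, and put $r=\bar y$. The element $y^{-1}p$ is a factor of $\delta$, so $y^{-1}p=x'w'$ as in the statement. If $yx'$ is reduced, we take $x=yx'$ and $w=w'$.

Otherwise, by Lemma \ref{nf}, we may assume that $x'=y^*x''$. Then
$$
p=rx''w'=(rx''r^{-1})(rw')\,,
$$
and the word $rx''r^{-1}$, obtained by conjugating each letter, is reduced. Let $z$ be a letter of $x''$. Apply to the equality $\delta=m\,rx''w'\,m'$ the retraction, $\theta_a$ or $\theta_b$, that does not kill $z$. We obtain a factorization of $\delta$ into atoms which has $r\bar z$ as a subword. Hence $r\bar z\in\DD$, and $rzr^{-1}\in\HH$ by (\ref{conj}). So we can take $x=rx''r^{-1}$ and $w=rw'$.

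By Lemma \ref{nf}(2), the element $w$ depends only on $p$, and so does $x$ up to swaps. The two cases above therefore also prove the second assertion.
\end{proof}

\begin{lemma}\label{div}
The set of factors of $\delta$ is $\PP$. For $xw\in\PP$ we have $w\le xw\le\bar xw$.
\end{lemma}

\begin{proof}
Let $x=y_1\cdots y_l$ be a word in halves, and let $w\in A$. In the product $\bar xw$, write $\bar y_i=y_iy_i^*$, and move $y_1^*,y_2^*,\dots$ to the right in turn. This gives
\begin{equation}\label{compl}
\bar xw=xw\,z_l\cdots z_1\,,\quad\text{where } z_i=v_i^{-1}y_i^*v_i \text{ and } v_i=\bar y_{i+1}\cdots\bar y_lw\,.
\end{equation}
If $xw\in\PP$, then $z_i\in\HH$ by (\ref{conj}), so $xw\le\bar xw\le\delta$. Similarly, $w^{-1}y_iw\in\HH$ for all $i$, so $w\le xw$.

Conversely, let $\delta=pq$ with $p,q\in M$. Write $p=xw$ and $q=x'w'$ as in Lemma \ref{factor}, and consider the word $z=z_l\cdots z_1$ of (\ref{compl}). We have $zA=p^{-1}A=x'A$. The singular part of $p^{-1}$ is the image of the inverse of that of $p$ under an automorphism of $\Omega$, so it has length $l$. Hence $z$ is reduced, and $z=x'$ in $\tilde A$ by Lemma \ref{nf}. It follows that $\delta=xw\,z\,w'=\bar xww'$. Thus $\bar xw\in\DD$ and $p\in\PP$.
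\end{proof}

\begin{lemma}\label{join}
Any two distinct elements $y,y'$ of $\HH$ have a least upper bound in $\PP$.
\end{lemma}

\begin{proof}
Let $r=\bar y$ and $r'=\bar y'$. Put
$$
j=\left\{\begin{array}{ll}
yy' &\text{if } rr'=r'r,\\
yr' &\text{if } rr'\neq r'r \text{ and } rr'\in\DD,\\
y'r &\text{if } rr'\neq r'r \text{ and } r'r\in\DD,\\
r\vee r' &\text{otherwise.}
\end{array}\right.
$$
The first case includes $r=r'$, where $j=r$. By (\ref{comm}), the four cases are mutually exclusive and $j\in\PP$. By Lemma \ref{div}, $j$ is an upper bound of $y$ and $y'$, and $j\le r\vee r'$.

Let $p=xw\in\PP$ be another upper bound. We show that $j\le p$. By Lemma \ref{factor}, up to symmetry there are three cases.

\medskip\noindent
{\it Case 1:} $r\le w$ and $r'\le w$. Then $j\le r\vee r'\le w\le p$.

\medskip\noindent
{\it Case 2:} $y$ and $y'$ are both initial in $x$. One of them has to be swapped with the other, so $r$ and $r'$ commute, and $x$ begins with $yy'$ up to swaps. Thus $j=yy'\le p$.

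\medskip\noindent
{\it Case 3:} $y$ is initial in $x$ and $r'\le w$. We may write $p=yx'w$, where $x'w\in\PP$. Since $w\le x'w$, we get $yr'\le yw\le p$. Moreover, $rr'$ is a subword of a factorization of $\bar xw$, so $rr'\in\DD$. Hence $j$ is $yy'$ or $yr'$, and in both cases $j\le yr'\le p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{garside}]
The proof has two steps.

\medskip\noindent
{\it Step 1: $\PP$ is a lattice.} A finite bounded poset is a lattice as soon as any two elements that cover a common element have a join \cite[Lemma 2.1]{BEZ}. Two elements covering $p\in\PP$ have the form $py$ and $py'$, with $y,y'\in\HH$. Their upper bounds in $\PP$ have the form $pq$, where $q$ is a factor of $\delta$ and $y,y'\le q$. The element $j$ of Lemma \ref{join} divides every such $q$, including $q=p^{-1}\delta$. So $pj$ lies in $\PP$ and is the join of $py$ and $py'$.

\medskip\noindent
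{\it Step 2: the natural map $\hat G\to\tilde A$ is an isomorphism,} where $\hat G$ is the group of Proposition \ref{crit}. Since $\DD\subset\PP$, there is a homomorphism $A\to\hat G$ which is the identity on $\DD$. In $\hat G$ we have $r=a_rb_r=b_ra_r$ for $r\in\RR$, so $r$ commutes with $a_r$. We also have
\begin{equation}\label{slide}
r'^{-1}a_rr'=a_{r'^{-1}rr'}\qquad\text{for } r,r'\in\RR \text{ with } rr'\in\DD\,,
\end{equation}
because $a_rr'$ and $r'a_{r'^{-1}rr'}$ are two factorizations of one element of $\PP$.

We check that the elements $\sigma_s$ and $a_{\sigma_s}$ of $\hat G$ satisfy the defining relations of $\tilde A$. Let $s<t$, $m=m_{st}$ and $d=\sigma_s\sigma_t$. Define atoms $r_i$, $i\in\Z$, by $r_1=\sigma_s$ and $r_ir_{i+1}=d$. Then $r_2=\sigma_t$ and $r_{i+m}=r_i$. By (\ref{slide}), $d^{-1}a_{r_i}d=a_{r_{i+2}}$.

If $m$ is even, then $\Delta_{st}=d^{m/2}$ commutes with $a_{r_1}$ and $a_{r_2}$. If $m$ is odd, then $\Delta_{st}=d^{(m-1)/2}\sigma_s$ conjugates $a_{r_1}$ to $a_{r_2}$. It also conjugates $a_{r_2}$ to $a_{r_1}$, since $\Delta_{st}^2=d^m$ commutes with $a_{r_1}$. Finally, if $m=2$, then $a_{r_1}a_{r_2}=a_{r_2}a_{r_1}$ is a relation of $\hat G$.

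We thus get a homomorphism $\tilde A\to\hat G$ whose composition with the natural map is the identity of $\tilde A$. By (\ref{slide}) and Proposition \ref{dual}(3), every $a_r$ is conjugate in $\hat G$ to some $a_{\sigma_s}$ by an element of $A$. So the image contains all the $a_r$ and all the $b_r=a_r^{-1}r$. The homomorphism is therefore surjective, and Proposition \ref{crit} concludes the proof.
\end{proof}

\section{Helly graphs}

The purpose of this section is to give a general way of assembling Garside groups into a Helly group.

Let $\Lambda$ be a finite graph with vertex set $S$. A subset of $S$ is {\it complete} if its elements are pairwise adjacent. A {\it Garside system} over $\Lambda$ assigns to each complete subset $T$ a Garside group $G_T$, with monoid $M_T$ and set of simple elements $\PP_T$, and to each $U\subset T$ an inclusion $G_U\subset G_T$. These inclusions are required to be compatible and to satisfy the following conditions for all $U,V\subset T$.

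\smallskip
(G1) $M_U\subset M_T$. If $p,q\in M_T$ and $pq\in G_U$, then $p,q\in M_U$.

\smallskip
(G2) $\PP_T\cap G_U=\PP_U$.

\smallskip
(G3) $G_U\cap G_V=G_{U\cap V}$.

\smallskip\noindent
For any $X\subset S$, let $G_X$ be the colimit of the groups $G_T$ over the complete subsets $T$ of $X$. Put $G=G_S$. A {\it symmetry} of the system is an automorphism $f$ of $\Lambda$, together with isomorphisms $G_T\to G_{f(T)}$ that respect the inclusions and the Garside structures.

\begin{thm}\label{helly}
The group $G$ is torsion-free. If a finite group $F$ acts on the system by symmetries, then $G\rtimes F$ is a Helly group. In particular, $G$ is a Helly group.
\end{thm}

The proof relies on a local criterion. A graph is {\it clique-Helly} if every family of pairwise intersecting maximal cliques has a common vertex. Its {\it triangle complex} is obtained by filling all its $3$-cycles.

\begin{prop}[Chalopin--Chepoi--Hirai--Osajda \cite{CCHO}]\label{local}
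A connected, locally finite, clique-Helly graph whose triangle complex is simply connected is a Helly graph. \qed
\end{prop}

A sublattice of a lattice is {\it convex} if it contains every element lying between two of its elements. Intervals are convex sublattices.

\begin{lemma}\label{convex}
(1) In any lattice, a finite family of pairwise intersecting convex sublattices has a common point.

(2) Let $U\subset T$ with $T$ complete. Condition (G1) alone implies that every left coset of $G_U$ is a convex sublattice of $G_T$.
\end{lemma}

\begin{proof}
(1) Convex sublattices are stable under intersection, so by induction it is enough to treat three of them, $K_1,K_2,K_3$. Take $x\in K_2\cap K_3$, $y\in K_1\cap K_3$ and $z\in K_1\cap K_2$. The element $(x\wedge y)\vee(y\wedge z)\vee(z\wedge x)$ lies between $y\wedge z$ and $y\vee z$, hence in $K_1$. By symmetry it also lies in $K_2$ and $K_3$.

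(2) If $h\le g\le h'$ with $h,h'\in G_U$, then (G1), applied to $h^{-1}g$ and $g^{-1}h'$, gives $g\in G_U$. Any two elements of $G_U$ have a lower bound and an upper bound in $G_U$. So their meet and their join in $G_T$ lie between elements of $G_U$, and hence belong to $G_U$. Finally, left multiplication preserves the order.
\end{proof}

For $p\in\PP_T$, let $[1,p]$ be the set of left divisors of $p$ in $M_T$. A {\it cell} of $G$ is a left translate of the image in $G$ of some $[1,p]$. A {\it piece} of $G$ is either a cell or a left coset of the image of some $G_U$, $U\subset S$.

\begin{lemma}\label{main}
(1) The groups $G_U$ embed in $G$, and $G_U\cap G_V=G_{U\cap V}$ for all $U,V\subset S$.

(2) If a piece of $G$ meets $G_U$, then the intersection is a piece of $G_U$. If the piece is a cell, then the intersection is a cell.

(3) A finite family of pairwise intersecting pieces has a common point.

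(4) If any two elements of a finite set $E\subset G$ lie in a common cell, then $E$ lies in a cell.
\end{lemma}

\begin{proof}
We first observe that (1) implies (2). This is clear for cosets. Let $K$ be a cell contained in a coset of $G_T$, with $T$ complete. After a translation by an element of $G_U$, we may assume that $1\in K$. Then $K$ is an interval of $G_T$, and $K\cap G_U=K\cap G_{T\cap U}$. By Lemma \ref{convex}, this is a finite convex sublattice, hence an interval $[g,h]$. The element $g^{-1}h$ is a factor of a simple element, so it lies in $\PP_T\cap G_{T\cap U}=\PP_{T\cap U}$. By (G1), the interval $[g,h]$ is a cell of $G_U$.

We prove (1), (3) and (4) together, by induction on $|S|$.

\medskip\noindent
{\it Case 1: $S$ is complete.} Then (1) is part of the hypotheses, and (3) follows from Lemma \ref{convex}. Let $\Delta$ be the Garside element of $G$. Every cell is contained in an interval $[k,k\Delta]$, and right multiplication by $\Delta$ preserves the order. So any $g,h\in E$ satisfy $h\Delta^{-1}\le g$. If $k$ is the meet of $E$, then $h\Delta^{-1}\le k\le h$ for all $h\in E$. Thus $E\subset[k,k\Delta]$, which proves (4).

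\medskip\noindent
{\it Case 2: $S$ contains two distinct non-adjacent vertices $s,t$.} Put $X=S\setminus\{s\}$, $Y=S\setminus\{t\}$ and $Z=X\cap Y$. Every complete subset lies in $X$ or in $Y$. By the inductive hypothesis we therefore have amalgamated products
$$
G=G_X\ast_{G_Z}G_Y\,,\qquad G_U=G_{U\cap X}\ast_{G_{U\cap Z}}G_{U\cap Y}\,.
$$

We prove (1). We have $G_{U\cap X}\cap G_Z=G_{U\cap Z}=G_{U\cap Y}\cap G_Z$. So a reduced expression in the second amalgam is also reduced in the first, and $G_U$ embeds in $G$ (see \cite{Ser}). Let $g\in G_U\cap G_V$. We show that $g\in G_{U\cap V}$ by induction on the number $l$ of syllables of $g$. If $l=0$, then $g\in G_{U\cap Z}\cap G_{V\cap Z}=G_{U\cap V\cap Z}$.

Suppose that $l\ge1$ and that the first syllable $g_1$ lies in $G_X$, say. The coset $g_1G_Z$ depends only on $g$, so it meets both $G_{U\cap X}$ and $G_{V\cap X}$. These two subgroups meet each other. By (3) and (1) for $G_X$, there exists $h\in g_1G_Z\cap G_{U\cap V\cap X}$. Then $h^{-1}g$ lies in $G_U\cap G_V$ and has $l-1$ syllables. This proves (1), and hence (2).

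We prove (3). Consider the Bass--Serre tree of the amalgam. Its vertices are the left cosets of $G_X$ and $G_Y$, and its edges are the left cosets of $G_Z$. The vertices and edges that meet a given piece form a subtree. Indeed, a cell is contained in a vertex, and $G_U$ is generated by $G_{U\cap X}$ and $G_{U\cap Y}$. For a finite family of pairwise intersecting pieces, these subtrees pairwise intersect, so they have a common vertex $v$.

Let $K,K'$ be two members of the family. Among the vertices that meet $K\cap K'$, let $w$ be one closest to $v$. Suppose that $w\neq v$, and let $e$ be the first edge of the path from $w$ to $v$. Both $K$ and $K'$ meet $e$. Up to translation, the sets $K\cap w$, $K'\cap w$ and $e$ are pairwise intersecting pieces of $G_X$ or of $G_Y$. By the inductive hypothesis they have a common point. This point lies in the other end of $e$, which contradicts the choice of $w$. So the intersections of our pieces with $v$ pairwise meet, and we conclude by the inductive hypothesis for $v$.

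We prove (4). Any two of the edges $gG_Z$, $g\in E$, have a common vertex. So they all have a common vertex $v$, and $E\subset v$. By (2), any two elements of $E$ lie in a common cell contained in $v$, and the inductive hypothesis applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{helly}]
The group $G$ is an iterated amalgam of torsion-free groups, so it is torsion-free.

Let $\Theta$ be the graph with vertex set $G$ in which two distinct elements are adjacent if they lie in a common cell. The neighbours of $1$ are the non-trivial elements $p^{-1}q$ with $p,q$ in the same $\PP_T$. So $\Theta$ is connected and locally finite. The group $G\rtimes F$ acts on $\Theta$ transitively on the vertices, with finite stabilizers.

By Lemma \ref{main}(4), the maximal cliques of $\Theta$ are cells. A family of pairwise intersecting maximal cliques is finite, by local finiteness. So $\Theta$ is clique-Helly by Lemma \ref{main}(3).

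Let $G'$ be the group with a generator $[g]$ for each $g$ equal or adjacent to $1$, and a relation $[g][g^{-1}h]=[h]$ whenever $1,g,h$ are pairwise equal or adjacent. The triangle complex of $\Theta$ is simply connected if the natural map $G'\to G$ is injective. By the presentation of a Garside group, $p\mapsto[p]$ extends to a homomorphism $G_T\to G'$ for each complete $T$. These homomorphisms are compatible, so they define a section $G\to G'$. This section is surjective, because $[p^{-1}q]=[p]^{-1}[q]$ for $p,q\in\PP_T$. Hence $G'\simeq G$, and $\Theta$ is a Helly graph by Proposition \ref{local}.
\end{proof}

\section{The conjugacy problem}

We now return to singular Artin groups.

\begin{thm}\label{fc}
If $\Gamma$ is of type FC, then $\tilde A$ is a torsion-free Helly group.
\end{thm}

\begin{proof}
Order $S$ totally, and let $\Lambda$ be the graph in which $s\neq t$ are adjacent if $m_{st}<\infty$. The complete subsets $T$ are exactly those for which $\Gamma_T$ is of spherical type. For such a $T$, let $G_T$ be the singular Artin group of $\Gamma_T$, with the Garside structure of Theorem \ref{garside}. Each defining relation of $\tilde A$ involves only one complete subset, so $\tilde A$ is the colimit of the $G_T$. By Theorem \ref{helly}, it is enough to check that they form a Garside system.

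Let $U,V\subset T$. The group $A_U$ embeds in $A_T$, so $\Omega_U$ is a full subgraph of $\Omega_T$. Hence $G_U$ embeds in $G_T$ by Proposition \ref{semi}. We have $M_U\subset M_T$ and $\PP_U\subset\PP_T$ by Proposition \ref{dual}(4).

Suppose that a product of elements of $\HH_T$ lies in $G_U$. Its images under $\theta_a$ and $\theta_b$ are products of atoms that lie in $A_U$. By Proposition \ref{dual}(4), all the labels lie in $\RR_U$. This proves (G1).

If $xw\in\PP_T\cap G_U$, then by (G1) the labels of $x$ and the element $w$ lie in $A_U$. So $\bar xw\in\DD_T\cap A_U=\DD_U$, and $xw\in\PP_U$. This proves (G2).

Finally, let $g\in G_U\cap G_V$ and $h=g\wedge1$. By Lemma \ref{convex}(2), $h\in G_U\cap G_V$. Thus $h^{-1}$ and $h^{-1}g$ are products of halves with labels in $\RR_U\cap\RR_V=\RR_{U\cap V}$. So $g\in G_{U\cap V}$, which proves (G3).
\end{proof}

\begin{prop}[Chalopin--Chepoi--Genevois--Hirai--Osajda \cite{CCGHO}]\label{cons}
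A Helly group is biautomatic, and it acts properly and cocompactly on a contractible simplicial complex. \qed
\end{prop}

In a biautomatic group the {\it simultaneous conjugacy problem} is solvable: one can decide whether two finite tuples $(u_i)$ and $(v_i)$ are conjugate by a single element. The argument of Gersten and Short \cite{GeSh} applies without change. Indeed, if $\gamma^{-1}u_i\gamma=v_i$ for all $i$, then the conjugates of the $u_i$ by the prefixes of a normal form of $\gamma$ have length at most $C\max_i(|u_i|,|v_i|)$, for a constant $C$. So it suffices to search the finite set of tuples with this bound.

\begin{corollary}
Assume that $\Gamma$ is of type FC.

\smallskip
(1) The group $\tilde A$ is biautomatic and has a finite classifying space. Its word problem is solvable in quadratic time, and its conjugacy problem and simultaneous conjugacy problem are solvable.

\smallskip
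(2) There is an algorithm that decides whether two elements of $SA$ are conjugate by an element of its group of units $A$.
\end{corollary}

\begin{proof}
Part (1) follows from Theorem \ref{fc} and Proposition \ref{cons}.

For (2), note that $A$ is a retract of $\tilde A$, so its word problem and its simultaneous conjugacy problem are solvable. Use Proposition \ref{semi} to write the two elements as $\tau_{u_1}\cdots\tau_{u_l}\alpha$ and $\omega\beta$, with $\omega\in\MM(\Omega)$ and $\alpha,\beta\in A$. The element $\omega$ is represented by finitely many words, and these can be listed. The two elements are conjugate by an element of $A$ if and only if one of these words has the form $\tau_{v_1}\cdots\tau_{v_l}$, with $(u_1,\dots,u_l,\alpha)$ and $(v_1,\dots,v_l,\beta)$ simultaneously conjugate in $A$.
\end{proof}

\section{Virtual braid groups}

The goal of this section is the following.

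\begin{thm}\label{virtual}
For every $n\ge2$, the virtual braid group $VB_n$ is a retract of a Helly group.
\end{thm}

\begin{corollary}
The conjugacy problem and the simultaneous conjugacy problem are solvable in $VB_n$, and $VB_n$ satisfies a quadratic isoperimetric inequality.
\end{corollary}

\begin{proof}
Two tuples in a retract are conjugate in the retract if and only if they are conjugate in the ambient group. The Dehn function of a retract is bounded by that of the ambient group. Now apply Proposition \ref{cons}.
\end{proof}

The proof of Theorem \ref{virtual} uses two known presentations.

\begin{prop}[Bardakov--Bellingeri \cite{BaBe}, see also \cite{GoPa2}]
We have $VB_n=KB_n\rtimes\Sym_n$. Here $KB_n$ is the Artin group with generators $\sigma_{ij}$, $1\le i\neq j\le n$, and relations
$$
\sigma_{ij}\sigma_{kl}=\sigma_{kl}\sigma_{ij}\,,\qquad \sigma_{ij}\sigma_{jk}\sigma_{ij}=\sigma_{jk}\sigma_{ij}\sigma_{jk}\,,
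$$
where different letters stand for different indices. The action is given by $\pi\sigma_{ij}\pi^{-1}=\sigma_{\pi(i)\pi(j)}$. \qed
\end{prop}

\begin{prop}[Kent--Peifer \cite{KePe}]\label{kp}
Let $k\ge3$. Consider the Artin group of type $B_k$, with generators $t,\sigma_1,\dots,\sigma_{k-1}$ in this order along the Coxeter graph, and with the label $4$ on the edge $\{t,\sigma_1\}$. Put $\rho=t\sigma_1\cdots\sigma_{k-1}$ and $\sigma_k=\rho\sigma_{k-1}\rho^{-1}$. Then this group is the semidirect product of the Artin group of type $\tilde A_{k-1}$, with standard generators $\sigma_1,\dots,\sigma_k$, by the infinite cyclic group $\langle\rho\rangle$. Moreover, $\rho\sigma_i\rho^{-1}=\sigma_{i+1}$, with indices modulo $k$. \qed
\end{prop}

\begin{proof}[Proof of Theorem \ref{virtual}]
We build a Garside system, and then a retraction.

\medskip\noindent
{\it Step 1: the Garside system.} Let $S$ be the set of arrows $i\to j$, $i\neq j$, on $\{1,\dots,n\}$. Join two arrows in $\Lambda$ if the corresponding generators of $KB_n$ satisfy a defining relation. Two arrows are non-adjacent exactly when they have the same tail, have the same head, or are opposite. So a subset $T$ is complete if and only if, as a directed graph, each of its components is a directed path or a directed cycle of length at least $3$.

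If $C$ is a directed path with $k$ arrows, let $G_C$ be the Artin group of type $A_k$ on the generators $\sigma_{ij}$, $(i\to j)\in C$. We give it the dual structure of Proposition \ref{dual} for the order of the arrows along the path.

If $C$ is a directed cycle with $k$ arrows, let $G_C$ be the semidirect product of the Artin group of type $\tilde A_{k-1}$ on the generators $\sigma_{ij}$, $(i\to j)\in C$, by an infinite cyclic group $\langle\rho_C\rangle$. Here conjugation by $\rho_C$ sends the generator of each arrow to that of the next arrow. Numbering the arrows consecutively identifies $G_C$ with the Artin group of type $B_k$, by Proposition \ref{kp}. We give it the dual structure for the order $t<\sigma_1<\dots<\sigma_{k-1}$, whose Garside element is $\rho_C$. Two numberings differ by conjugation by a power of $\rho_C$, so they define the same Garside structure.

For a complete subset $T$, let $G_T$ be the direct product of the groups $G_C$ over the components $C$ of $T$, with the product Garside structure.

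The inclusions and the conditions (G1)--(G3) can be checked on each component $C$ of $T$ separately. Let $U$ be a proper subset of $C$. If $C$ is a cycle, choose the numbering so that the last arrow is not in $U$. Then, whether $C$ is a path or a cycle, $G_U$ is a standard parabolic subgroup of the spherical type Artin group $G_C$, with its induced dual structure. So (G1) and (G2) follow from Proposition \ref{dual}(4). For two proper subsets of $C$, condition (G3) is the intersection property of standard parabolic subgroups in the Artin group of type $A_k$ or $\tilde A_{k-1}$. It is trivial if one of the subsets is $C$.

We have thus defined a Garside system. The group $\Sym_n$ acts on it by symmetries, through $\sigma_{ij}\mapsto\sigma_{\pi(i)\pi(j)}$ and $\rho_C\mapsto\rho_{\pi(C)}$. Let $G$ be its colimit. By Theorem \ref{helly}, $G\rtimes\Sym_n$ is a Helly group.

\medskip\noindent
{\it Step 2: the retraction.} Every defining relation of $KB_n$ holds in some $G_T$. So there is a homomorphism $\iota:VB_n\to G\rtimes\Sym_n$ which sends each $\sigma_{ij}$ and each permutation to itself.

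For a directed cycle $C$, let $\pi_C\in\Sym_n$ be the cyclic permutation that sends $i$ to $j$ for each arrow $i\to j$ of $C$. In $VB_n$, conjugation by $\pi_C$ sends the generator of each arrow of $C$ to that of the next arrow. Moreover, $\pi_C$ commutes with the $\sigma_{kl}$ and the $\pi_{C'}$ whose indices are disjoint from those of $C$. Hence $\sigma_{ij}\mapsto\sigma_{ij}$ and $\rho_C\mapsto\pi_C$ define compatible homomorphisms $G_T\to VB_n$, and therefore a homomorphism $G\to VB_n$. Since $\pi\pi_C\pi^{-1}=\pi_{\pi(C)}$, it extends, by the identity on $\Sym_n$, to a homomorphism $G\rtimes\Sym_n\to VB_n$. This homomorphism is a left inverse of $\iota$.
\end{proof}

\section{Other questions}

\subsection{Beyond type FC}

The proof of Theorem \ref{garside} requires the divisors of $\delta$ in the dual monoid to form a finite lattice, and Section 4 only treats amalgams over trees. Our methods therefore leave the conjugacy problem in $\tilde A$ open when $\Gamma$ is not of type FC.

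\begin{question}
Is $\tilde A$ biautomatic whenever $A$ is biautomatic?
\end{question}

\subsection{Virtual and welded braids}

Theorem \ref{virtual} does not say that $VB_n$ itself is biautomatic. Nor does it give any information on its quotient, the welded braid group.

\begin{question}
Is $VB_n$ biautomatic? Is the conjugacy problem solvable in the welded braid groups?
\end{question}

\end{document}
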